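\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{microtype}
\usepackage[top=1.1in,bottom=1.4in,left=1.3in,right=1.3in]{geometry}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{MW}{Milnor--Wood theorem \cite{Milnor, Wood}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\title{Flat bundles over negatively curved manifolds}
\author{Claude}
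\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study which manifold bundles over a given base are topologically flat. Over a closed negatively curved manifold $B$, we show that there is no stable obstruction: if $E \to B$ is \emph{any} smooth bundle with closed fiber $M$ and structure group $\Diff_0(M)$, then $E \times S^k \to B$ is flat for all $k \geq 2\dim B - 2$. The base is not changed, even by a finite cover. Many bundles need no sphere factor. For instance, every principal $\SO(N)$ bundle over $B$ is topologically flat when $N \geq 2\dim B-1$, whatever its Pontryagin classes.
\end{abstract}

\setcounter{section}{1}

\bigskip

Let $E \to B$ be a fiber bundle whose fiber $F$ is a closed manifold. We call it \emph{flat} if it is isomorphic, as a topological bundle, to $(\wt B \times F)/\pi_1(B)$ for some homomorphism $\pi_1(B) \to \Homeo(F)$. Equivalently, $E$ carries a $C^0$ foliation transverse to the fibers. A basic problem is to decide which bundles over a given base are flat. Bounds on characteristic classes give necessary conditions, and this is a main reason to study the bounded cohomology of $\Homeo(F)$. Sufficient conditions require constructing actions of the given group $\pi_1(B)$. For circle bundles over surfaces, both halves of the problem were solved by Milnor and Wood.

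\begin{MW}
An oriented circle bundle over a closed oriented surface of genus $g \geq 1$ is flat if and only if its Euler number has absolute value at most $2g-2$.
\end{MW}

For fibers of higher dimension, the analogous inequalities tend to fail. Calegari \cite{Calegari} showed this for plane bundles. Mann \cite{Mann} treated Seifert fibered 3-manifolds, giving flat bundles with arbitrary Euler number over a surface of genus 3. Answering a question of Ghys, Monod and Nariman \cite{MN} proved that the Euler and Pontryagin classes of flat $S^3$ bundles are unbounded, and Fournier-Facio, Monod and Nariman \cite{FMN} obtained unboundedness results for Euclidean and sphere bundles in higher dimensions. The arguments of \cite{MN, FMN} are vanishing theorems for bounded cohomology, and do not identify any particular bundle as flat.

The general existence theorems change the base. By a theorem of Thurston \cite{Thurston}, every topological bundle is \emph{cobordant} to a flat one. Meigniez \cite{Meigniez} and Freedman \cite{Freedman} have given versions with control on the cobordism, but the fundamental group of the base is still enlarged, in a way that depends on the bundle.

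Here we keep the base fixed, and instead stabilize the fiber. Our main result says that, in negative curvature, this removes every obstruction.

\begin{thm} \label{stable thm}
Let $B$ be a closed Riemannian manifold of dimension $d \geq 2$ and negative sectional curvature. Let $E \to B$ be a smooth bundle with closed, connected fiber $M$ and structure group $\Diff_0(M)$. Then the $M \times S^k$ bundle
$$E \times S^k \to B$$
is flat for every $k \geq 2d-2$. If $B$ is stably parallelizable, it is flat for every $k \geq d$.
\end{thm}

The condition on the structure group says only that the monodromy $\pi_1(B) \to \pi_0\Diff(M)$ is trivial; it is weakened in Remark \ref{monodromy rem}. The sphere factor is a \emph{trivial} bundle, and $k$ depends on neither $E$ nor $M$. By the Milnor--Wood theorem, this factor cannot be omitted in general.

Theorem \ref{stable thm} yields unboundedness statements like Mann's in every degree. Suppose that $B$ is oriented, and that a class in $H^d(B\Homeo_0(M \times S^k);\R)$ is nonzero on $E_0 \times S^k$ for some smooth $M$ bundle $E_0 \to S^d$. Pulling back $E_0$ by maps $B \to S^d$ of all degrees, we see that the class takes unbounded values on flat bundles over $B$.

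We will derive Theorem \ref{stable thm} from a more general statement, in which the fiber only needs to be a bundle over a sphere.

\begin{thm} \label{sphere thm}
Let $B$ and $M$ be as above. Let $W$ be a vector bundle over $B$, possibly of rank zero, and let $X \to B$ be the unit sphere bundle of $TB \oplus W$. For every smooth $M$ bundle $E \to X$ with structure group $\Diff_0(M)$, the composite bundle $E \to X \to B$ is flat.
\end{thm}

This applies to some familiar bundles with no stabilization at all.

\begin{cor} \label{principal cor}
Let $B$ be as in Theorem \ref{stable thm}.
\begin{enumerate}[(a)]
\item Let $N \geq 2d-1$, or let $N > d$ if $B$ is stably parallelizable. Let $G$ be $\SO(N)$, or $\Un(n)$ or $\SU(n)$ with $N = 2n$, or $\Sp(n)$ with $N = 4n$. Then every principal $G$ bundle over $B$ is flat as a topological bundle.
\item Let $B$ be orientable of dimension $3$, and let $L$ be the total space of a principal circle bundle over $S^2$. Then $P \times_{\SO(2)} L \to B$ is flat for every principal circle bundle $P \to B$.
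\end{enumerate}
\end{cor}

By Chern--Weil theory, a bundle as in (a) with a nonzero real characteristic class of positive degree has no flat structure with holonomy in $G$. Part (b) is a version of Mann's theorem for the fibers $L$, with the surface group replaced by the fundamental group of any closed orientable hyperbolic 3-manifold.

\medskip
The proof of Theorem \ref{sphere thm} starts from the classical flat structure on the unit tangent bundle of $B$, in which two vectors lie on the same leaf when their geodesics are asymptotic. To lift such a leaf to $E$, one carries a fiber out along one geodesic, across to the other, and back. It is well known in hyperbolic dynamics that this procedure converges, to the \emph{stable holonomy}, if transport distorts the fibers more slowly than the geodesics approach each other; see \cite{BP, NT, Sadovskaya}. For a given connection on a given bundle there is no reason for this to hold. Our main point, Proposition \ref{slow prop}, is that it can always be arranged: every bundle with structure group $\Diff_0(M)$ has connections whose distortion along the geodesic flow grows at an arbitrarily small exponential rate. The reason is that such a bundle is trivial away from a set of codimension two, and in general position an orbit meets this set only a bounded number of times. This use of general position is modeled on the construction of sets with small boundary in topological dynamics \cite{Kulesza, Lindenstrauss}.

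Section \ref{prelim sec} collects the estimates we need on parallel transport and on geodesics. The theorems and their corollaries are proved in Section \ref{proof sec}.

\paragraph{Bases containing tori.}
Some hypothesis on $B$ is necessary, because the following obstruction survives any stabilization of the fiber.

\begin{thm}[Hirsch--Thurston \cite{HT}] \label{HT thm}
If $E \to B$ is a flat bundle with closed manifold fiber and $\pi_1(B)$ is amenable, then $H^*(B;\R) \to H^*(E;\R)$ is injective.
\end{thm}

\noindent Suppose that some map $T^2 \to B$ is nonzero on $H_2(\,\cdot\,;\R)$, and take a circle bundle $E \to B$ whose Euler class is nonzero on this torus. The Euler class vanishes on $E$. Applying Theorem \ref{HT thm} over $T^2$, we see that $E \times F \to B$ is not flat for any closed manifold $F$. Over an arbitrary base, Maruyama \cite{Maruyama} refines this obstruction by showing that Euler classes of flat sphere bundles are \emph{weakly bounded}. That condition is automatic in negative curvature. In dimension 3, tori and Theorem \ref{stable thm} account for all aspherical manifolds:

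\begin{cor} \label{three cor}
A closed, orientable, aspherical 3-manifold $B$ is hyperbolic if and only if $E \times S^3 \to B'$ is flat for every finite cover $B'$ of $B$ and every smooth bundle $E \to B'$ with closed, connected fiber and trivial monodromy.
\end{cor}


\section{Preliminaries} \label{prelim sec}

Throughout, $B$ is connected, $\Gamma = \pi_1(B)$, and a tilde denotes pullback to the universal cover $\wt B$. The letter $C$ denotes a constant that may change from line to line. We will recognize flat bundles by the following standard criterion.

\begin{lem} \label{criterion lem}
Let $E \to B$ be a bundle. Suppose we are given maps $H_{xy} \colon \wt E_x \to \wt E_y$ for all $x, y \in \wt B$, such that $(e,y) \mapsto H_{xy}(e)$ is continuous on $\wt E \times \wt B$, and
$$H_{xx} = \id, \qquad H_{yy'} \circ H_{xy} = H_{xy'}, \qquad \gamma \circ H_{xy} = H_{\gamma x, \gamma y} \circ \gamma \quad (\gamma \in \Gamma).$$
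Then $E \to B$ is flat.
\end{lem}

\begin{proof}
Fix $o \in \wt B$. The formula $\rho(\gamma) = H_{\gamma o, o} \circ \gamma$ defines an action of $\Gamma$ on $\wt E_o$, and $(x,e) \mapsto H_{ox}(e)$ is an equivariant homeomorphism $\wt B \times \wt E_o \to \wt E$ over $\wt B$.
\end{proof}

\paragraph{Parallel transport.}
Let $E \to X$ be a smooth bundle over a closed manifold, with closed, connected fiber. By a \emph{connection} we mean a smooth distribution complementary to the fibers. Fix Riemannian metrics on $X$ and $E$, and give $TX$ the Sasaki metric. Each fiber carries its intrinsic distance, which by compactness is uniformly comparable to the distance in $E$. We write $\dist_\infty$ for the uniform distance between two maps into the same fiber.

Parallel transport along a $C^1$ path $c$ is a diffeomorphism $A_c$ between the fibers over its endpoints, and depends continuously on $c$ in the $C^1$ topology. The logarithmic derivative of the length of a transported vertical vector is bounded by a constant times the speed of $c$. Hence $A_c$ is $\exp(C \cdot \mathrm{length}(c))$-bi-Lipschitz.

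If $p, p' \in X$ are closer than the injectivity radius, let $\tau(p,p') \colon E_p \to E_{p'}$ be transport along the shortest geodesic.

\begin{lem} \label{ribbon lem}
Given $V > 0$, there are $C$ and $\delta_0 > 0$ such that the following hold for all $\delta \leq \delta_0$.
\begin{enumerate}[(a)]
\item Let $c, c' \colon [t,s] \to X$ be $C^1$ paths of speed at most $V$, with $s - t \leq 1$ and $\dist(\dot c, \dot c') \leq \delta$ at all times. Then
$$\dist_\infty\Big(A_{c'}^{-1} \circ \tau\big(c(s),c'(s)\big) \circ A_c,\ \tau\big(c(t),c'(t)\big)\Big) \leq C\delta.$$
\item If $p, p', p''$ are pairwise within distance $\delta$, then
$$\dist_\infty\big(\tau(p',p'') \circ \tau(p,p'),\ \tau(p,p'')\big) \leq C\delta.$$
\end{enumerate}
\end{lem}

\begin{proof}
It is enough to show that each of the four maps being compared moves points a distance at most $C\delta$ in $E$. This is clear for the maps $\tau$, which proves (b).

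For (a), embed $E$ in a Euclidean space. The horizontal lift of a vector $\xi \in TX$ to a point $e \in E$ above it is a smooth function of $(e,\xi)$, so it is Lipschitz on the compact set where $|\xi| \leq V$. Thus any horizontal lifts $e(\cdot)$ of $c$ and $e'(\cdot)$ of $c'$ satisfy
$$|\dot e - \dot e'| \leq C\big(|e - e'| + \delta\big).$$
If $e'(s) = \tau(c(s),c'(s))\,e(s)$, then $|e(s) - e'(s)| \leq C\delta$, and Gronwall's inequality gives $|e(t) - e'(t)| \leq C\delta$.
\end{proof}

The lemma holds with the same constants for the pullback of $E$ to a covering space of $X$.

\subsection{The flat structure on the sphere bundle} \label{sphere sec}

Let $B$, $W$ and $X$ be as in Theorem \ref{sphere thm}. Scale the metric on $B$ to have curvature at most $-1$, and give $W$ a metric and a metric connection, so that
$$X = \{(v,w) \in TB \oplus W : |v|^2 + |w|^2 = 1\}.$$
We describe the flat structure on $X \to B$ obtained by adding the sphere at infinity to the unit sphere bundle $S(\wt W)$. Compactifications of this kind are standard; compare \cite{FH}.

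Let $\overline B = \wt B \cup \partial \wt B$ be the visual compactification \cite[II.8]{BH}. For $x \in \wt B$ and $z \in \overline B$, put $r = \dist(x,z) \in [0,\infty]$. If $z \neq x$, let $(x_t)_{t \in \R}$ be the unit speed geodesic with $x_0 = x$ that heads toward $z$. It depends continuously on $(x,z)$. The function
$$b(x,y,z) = \dist(y,z) - \dist(x,z)$$
extends continuously to $z \in \overline B$, and satisfies $|b(x,y,z)| \leq \dist(x,y)$ and $b(x,y',z) = b(x,y,z) + b(y,y',z)$.

Let $\Sigma = S(\wt W) \sqcup \partial \wt B$. We write its points as $\sigma = (z,w)$, where either $z \in \wt B$ and $w$ is a unit vector in $\wt W_z$, or $z \in \partial \wt B$ and $w = 0$. Give $\Sigma$ the topology generated by the open subsets of $S(\wt W)$ and the preimages of open subsets of $\overline B$. Let $P_{zx}$ be parallel transport in $\wt W$ along the geodesic from $z$ to $x$, and define
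$$\Theta \colon \wt B \times \Sigma \to \wt X, \qquad \Theta(x,\sigma) = \big(\tanh(r)\, \dot x_0,\ \sech(r)\, P_{zx}w\big).$$
This is to be read as $(0,w)$ if $r = 0$, and as $(\dot x_0, 0)$ if $r = \infty$.

The map $\Theta$ is a $\Gamma$-equivariant bijection over $\wt B$. On $\{r < \infty\}$ it is smooth, because $\tanh(r)/r$ and $\sech(r)$ are even functions. It is continuous where $r = \infty$, because its first component is a continuous function of $(x,z)$ and its second has norm $\sech(r)$. The inverse is also continuous: $z$ is a continuous function of the first component, and on $\{r < \infty\}$ one then recovers $w$ continuously from the second. So $\Theta$ is a homeomorphism, and exhibits $X \to B$ as a flat bundle.

On the leaf $\Theta(\wt B \times \{\sigma\})$, consider the paths that lie over geodesics toward $z$:
$$c_{x,\sigma}(t) = \Theta(x_t,\sigma), \qquad 0 \leq t \leq r.$$
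Here and below $t$ is finite, and the path is constant if $r=0$.

\begin{lem} \label{converge lem}
The paths $c_{x,\sigma}$ have uniformly bounded speed, and $\dot c_{x,\sigma}(t)$ is a continuous function of $(x,\sigma,t)$ on the set where $0 \leq t < r$. For each $D > 0$ there is $C$ such that, if $\dist(x,y) \leq D$ and $b = b(x,y,z)$, then
$$\dist\big(\dot c_{x,\sigma}(t),\ \dot c_{y,\sigma}(t+b)\big) \leq Ce^{-t} \qquad \text{for } D + 1 \leq t \leq r.$$
\end{lem}

\begin{proof}
Put $w_t = P_{zx_t}w$, with $w_t = 0$ if $r = \infty$, and put $\alpha = \tanh(r-t)$ and $\beta = \sech(r-t)$. Then $c_{x,\sigma}(t) = (\alpha \dot x_t, \beta w_t)$. Since $\dot x_t$ and $w_t$ are parallel, $\dot c_{x,\sigma}(t)$ is the sum of the horizontal lift of $\dot x_t$ and the vertical vector $(-\beta^2 \dot x_t, \alpha\beta w_t)$. This gives the bound on the speed. It also gives continuity, since $w_t$ only appears multiplied by $\beta$, which tends to $0$ as $r \to \infty$.

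The same formula expresses $\dot c_{x,\sigma}(t)$ as a smooth, equivariant function of $(\dot x_t, w_t, \alpha, \beta)$, which ranges over a cocompact set. The point $y_{t+b}$ is at the same distance from $z$ as $x_t$, so it has the same values of $\alpha$ and $\beta$. Writing $w'_t$ for the transport of $w$ to $y_{t+b}$, it therefore suffices to show that $(\dot x_t, w_t)$ and $(\dot y_{t+b}, w'_t)$ are within distance $Ce^{-t}$.

Let $\delta_t = \dist(x_t, y_{t+b})$, so $\delta_0 \leq 2D$. If $r < \infty$, comparing the isosceles triangle $z, x_0, y_b$ with a triangle in the hyperbolic plane gives
$$\sinh(\delta_t/2) \leq \frac{\sinh(r-t)}{\sinh(r)} \sinh(D) \leq e^{-t}\sinh(D) \qquad (0 \leq t \leq r).$$
By continuity in $z$, the resulting bound $\delta_t \leq Ce^{-t}$ also holds when $r = \infty$. Next, $\dot x_t = -\exp_{x_t}^{-1}(x_{t-1})$, and the map $(p,q) \mapsto \exp_p^{-1}(q)$ is smooth and equivariant. It is therefore Lipschitz on the convex, cocompact set $\{\dist(p,q) \leq 1\}$, and $\dist(\dot x_t, \dot y_{t+b}) \leq Ce^{-t}$.

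It remains to compare $w_t$ and $w'_t$ when $r < \infty$. After transport along the segment $[x_t, y_{t+b}]$, they differ by the holonomy of $\wt W$ around the triangle $z, x_t, y_{t+b}$. Fill this triangle by coning the segment to $z$. A normal Jacobi field $J$ with $J(0) = 0$ satisfies $|J(s)| \leq |J(\ell)| \sinh(s)/\sinh(\ell)$ for $0 \leq s \leq \ell$, so $\int_0^\ell |J| \leq |J(\ell)|$. Hence the cone has area at most $\delta_t$. As the curvature of $W$ is bounded, the holonomy is within $C\delta_t$ of the identity.
\end{proof}


\section{Proof of Theorems \ref{stable thm} and \ref{sphere thm}} \label{proof sec}

We will lift the flat structure of Section \ref{sphere sec} to $E$ by parallel transport along the paths $c_{x,\sigma}$. Most of the work is in the choice of connection, and this part applies to quite general flows.

Let $Y$ be a closed manifold of dimension $n$, and let $\phi_t$ be the flow of a smooth, nowhere vanishing vector field $\xi$ on $Y$. Assume that, for each $T$, the flow has only finitely many closed orbits of period at most $T$. The geodesic flow of a closed negatively curved manifold has this property, since each free homotopy class contains at most one closed geodesic.

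\begin{defi}
A connection on a bundle over $Y$ is \emph{$\epsilon$-slow} if there is a constant $C$ such that parallel transport along any orbit segment of duration $t$ is $Ce^{\epsilon t}$-bi-Lipschitz.
\end{defi}

We begin by constructing partitions of unity in which three of the functions rarely overlap along an orbit. What matters is that the constants $C_1$ and $2n$ below do not depend on $T$.

\begin{lem} \label{partition lem}
Let $\{O_i\}_{i \in I}$ be a finite open cover of $Y$. There is a constant $C_1$ with the following property. For every integer $T \geq 1$, there is a smooth partition of unity $\psi = (\psi_i) \colon Y \to \R^I$ subordinate to the cover such that, for every $y \in Y$,
\begin{enumerate}[(i)]
\item the path $t \mapsto \psi(\phi_t y)$, $0 \leq t \leq 1$, has length at most $C_1$;
\item at most $2n$ of the intervals $[0,1], [1,2], \dots, [T-1,T]$ contain a time $t$ at which three or more of the numbers $\psi_i(\phi_t y)$ are nonzero.
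\end{enumerate}
\end{lem}

\begin{proof}
Consider the smooth maps $u = (u_i) \colon Y \to \R^I$ such that
\begin{equation} \label{support eq}
u_i < \max_j u_j - 1 \quad \text{on } Y \setminus O_i, \text{ for each } i.
\end{equation}
This is an open condition, and it is satisfied by $2|I|$ times any partition of unity subordinate to the cover. Fix a smooth nondecreasing function $\chi \colon \R \to [0,1]$ that equals $0$ on $(-\infty,-1]$ and $1$ on $[0,\infty)$. For $u$ satisfying \eqref{support eq} and $\lambda \geq 1$, set
$$a_i = \prod_{j \neq i} \chi\big(\lambda(u_i - u_j)\big), \qquad \psi_i = \frac{a_i}{\sum_j a_j}.$$
We have $a_i = 1$ where $u_i$ is maximal, so the denominator is at least $1$. Also
\begin{equation} \label{near tie eq}
u_i \geq \max_j u_j - 1/\lambda \quad \text{on the support of } \psi_i.
\end{equation}
By \eqref{support eq}, $\psi$ is a partition of unity subordinate to the cover. We will choose first an open set of maps $u$, then $u$ itself, and finally $\lambda$. Only the last two choices depend on $T$.

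\medskip
\noindent\emph{Step 1: bounding the length.}
Since $\xi$ does not vanish, the equations $\xi f = \xi^2 f = \dots = \xi^{n+1} f = 0$ define a submanifold of codimension $n+1$ in the space of $(n+1)$-jets of functions on $Y$. By Thom's transversality theorem, there is a map satisfying \eqref{support eq} for which none of the differences $f = u_i - u_j$, $i \neq j$, satisfies these equations at any point. By compactness, there are a $C^\infty$ open neighborhood $\mathcal U$ of this map and $\eta > 0$ such that every $u \in \mathcal U$ satisfies \eqref{support eq}, and each of its differences $f$ satisfies
$$\max_{1 \leq l \leq n+1} |\xi^l f| \geq \eta \qquad \text{and} \qquad \max_{1 \leq l \leq n+2} |\xi^l f| \leq \eta^{-1}$$
everywhere on $Y$.

On an orbit segment of duration $\eta^2/2$, one of the functions $\xi^l f$ with $1 \leq l \leq n+1$ then has no zero. By Rolle's theorem, $\xi f$ has at most $n$ zeros there, so the segment splits into at most $n+1$ pieces on which $f$ is monotone. The total variation of $\chi(\lambda f)$ on each piece is at most $1$, whatever the value of $\lambda$. Now $\psi$ is a Lipschitz function of the numbers $\chi(\lambda(u_i - u_j))$, with a constant depending only on $|I|$. So (i) holds with a single constant $C_1$, for all $u \in \mathcal U$ and all $\lambda \geq 1$.

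\medskip
\noindent\emph{Step 2: general position.}
Fix $T$. Call a point of $Y$ a \emph{tie} if three of the functions $u_i$, with distinct indices, agree there. We claim that $u \in \mathcal U$ can be chosen so that, for every $y$, there are at most $n$ times $t \in [0,T]$ at which $\phi_t y$ is a tie.

Let $Q \subset Y \times \R^{n+1}$ be the open set of points $q = (y,t_0,\dots,t_n)$ such that $\phi_{t_0}y, \dots, \phi_{t_n}y$ are pairwise distinct. It has dimension $2n+1$. Choose a triple of distinct indices $(i_m,j_m,k_m)$ for each $0 \leq m \leq n$, and define $F_u \colon Q \to \R^{2n+2}$ by
$$F_u(q) = \Big( (u_{i_m} - u_{j_m})(\phi_{t_m}y),\ (u_{j_m} - u_{k_m})(\phi_{t_m}y) \Big)_{0 \leq m \leq n}.$$
For fixed $q$, the linear map $u \mapsto F_u(q)$ is surjective, because the $n+1$ points are distinct. Given a compact set $Q_0 \subset Q$, we can therefore find a finite dimensional subspace $\mathcal V \subset C^\infty(Y,\R^I)$ on which this map is surjective for all $q$ in a neighborhood $Q_1$ of $Q_0$. For any $u$, the set
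$$\{(u',q) \in \mathcal V \times Q_1 : F_{u+u'}(q) = 0\}$$
is a manifold of dimension $\dim \mathcal V - 1$, so its projection to $\mathcal V$ has measure zero. Thus the set of $u$ for which $F_u$ has no zero on $Q_0$ is dense, and it is clearly open. Exhausting $Q$ by compact sets and running through the finitely many choices of triples, we find a residual set of $u$ for which no orbit contains $n+1$ distinct ties.

The same argument, with two equations on a one dimensional manifold, shows that for a residual set of $u$ there is no tie on any of the finitely many closed orbits of period at most $T$. By Baire's theorem, some $u \in \mathcal U$ has both properties. If $y$ does not lie on one of these closed orbits, then $t \mapsto \phi_t y$ is injective on $[0,T]$. This proves the claim.

\medskip
\noindent\emph{Step 3: choosing $\lambda$.}
With $u$ as in Step 2, suppose that (ii) fails for a sequence $\lambda_\nu \to \infty$, at points $y_\nu$. Pass to a subsequence along which $y_\nu \to y$, the same $2n+1$ intervals contain offending times, the triple of indices for each of these intervals is constant, and the offending times converge. By \eqref{near tie eq}, each of these intervals contains a time $t$ at which $\phi_t y$ is a tie. A time lies in at most two of the intervals, so there are at least $n+1$ such times, contradicting Step 2. Hence (ii) holds for all large $\lambda$.
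\end{proof}

Next we use these partitions of unity to pull back one fixed connection from the nerve of the cover.

\begin{prop} \label{slow prop}
Let $E \to Y$ be a smooth bundle with closed, connected fiber $M$ and structure group $\Diff_0(M)$. For every $\epsilon > 0$, it has an $\epsilon$-slow connection.
\end{prop}

\begin{proof}
Take a finite good cover $\{O_i\}_{i \in I}$ of $Y$, and let $K \subset \R^I$ be its nerve. Any partition of unity subordinate to the cover is a homotopy equivalence $\psi \colon Y \to K$, and any two of these are homotopic. Let $U$ be an open neighborhood of $K$ in $\R^I$ that retracts to $K$. There is then a smooth map $g \colon U \to Y$ such that $g \circ \psi$ is homotopic to the identity for every such $\psi$. Put $E' = g^*E$. For every smooth partition of unity $\psi$, the smooth bundles $\psi^*E'$ and $E$ are isomorphic.

The structure group of $E'$ is connected, so $E'$ is trivial over an open neighborhood of the graph $K^{(1)}$. Choose a connection and a fiberwise Riemannian metric on $E'$ that agree with the product connection and a constant metric near $K^{(1)}$. Along a path in $K$, the logarithmic derivative of the length of a transported vertical vector is bounded in absolute value by a constant $C_2$ times the speed, and it is zero whenever the path is in $K^{(1)}$. The constant $C_2$ depends only on these choices.

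Now let $T \geq 2nC_1C_2/\epsilon$ be a positive integer, and take $\psi$ from Lemma \ref{partition lem}. Give $\psi^*E'$ the pulled back connection and fiber metrics. Note that $\psi(y) \in K^{(1)}$ exactly when at most two of the numbers $\psi_i(y)$ are nonzero. By (i) and (ii), the image under $\psi$ of an orbit segment of duration at most $T$ has length at most $2nC_1$ outside $K^{(1)}$. Transport along such a segment is therefore bi-Lipschitz with constant
$$e^{2nC_1C_2} \leq e^{\epsilon T}.$$
It follows that transport along a segment of any duration $t$ is $e^{\epsilon T}e^{\epsilon t}$-bi-Lipschitz. Finally, carry the connection over to $E$ by a bundle isomorphism. Any two fiberwise metrics on $E$ are uniformly comparable, so this only changes the constant in front of $e^{\epsilon t}$.
\end{proof}

\paragraph{Proof of Theorem \ref{sphere thm}.}
We use the notation of Section \ref{sphere sec}. Let $Y = \{(v,0)\} \subset X$ be the unit tangent bundle of $B$, with its geodesic flow. By Proposition \ref{slow prop}, the restriction $E|_Y$ has a $\frac12$-slow connection. The open set $\{v \neq 0\} \subset X$ deformation retracts to $Y$ by the map $\pi(v,w) = (v/|v|,0)$, so over this set $E$ is isomorphic to $\pi^*(E|_Y)$. Choose a connection on $E$ that agrees with the pullback of the slow connection over $\{|v| \geq 1/2\}$.

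For $x \in \wt B$ and $\sigma = (z,w) \in \Sigma$, let $A_x^t$ denote transport in $\wt E$ along $c_{x,\sigma}|_{[0,t]}$. We omit $\sigma$ from the notation. As long as $r - t \geq 1$, the path $c_{x,\sigma}(t)$ lies over $\{|v| \geq \tanh 1\} \subset \{|v| \geq 1/2\}$, and its image under $\pi$ is the orbit $t \mapsto \dot x_t$ of the geodesic flow. The rest of the path has bounded length. Hence there is $C$, independent of $x$, $\sigma$ and $t$, such that
\begin{equation} \label{growth eq}
A_x^t \text{ is } Ce^{t/2}\text{-bi-Lipschitz} \qquad (0 \leq t \leq r).
\end{equation}

Our aim is to define maps $h^{xy}$ from the fiber of $\wt E \to \wt X$ over $\Theta(x,\sigma)$ to the fiber over $\Theta(y,\sigma)$. Fix $D > 0$, suppose $\dist(x,y) < D$, and write $r = \dist(x,z)$ and $b = b(x,y,z)$. From now on constants may depend on $D$. Choose $t_0 \geq D+1$ so that, for $t \geq t_0$, the bound $Ce^{-t}$ of Lemma \ref{converge lem} is less than the constant $\delta_0$ of Lemma \ref{ribbon lem}. For $t_0 \leq t \leq r$, set
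$$h_t^{xy} = (A_y^{t+b})^{-1} \circ \tau_t \circ A_x^t, \qquad \text{where } \tau_t = \tau\big(c_{x,\sigma}(t),\, c_{y,\sigma}(t+b)\big).$$

Let $t \leq s \leq \min(t+1,r)$, and let $c$ and $c'$ be the restrictions of $c_{x,\sigma}(\,\cdot\,)$ and $c_{y,\sigma}(\,\cdot + b)$ to $[t,s]$. Then
$$h_s^{xy} = (A_y^{t+b})^{-1} \circ \big(A_{c'}^{-1} \circ \tau_s \circ A_c\big) \circ A_x^t.$$
By Lemmas \ref{converge lem} and \ref{ribbon lem}(a), the middle factor is within $Ce^{-t}$ of $\tau_t$. By \eqref{growth eq}, $h_s^{xy}$ is then within $Ce^{-t/2}$ of $h_t^{xy}$. Summing a geometric series gives
\begin{equation} \label{cauchy eq}
\dist_\infty(h_s^{xy}, h_t^{xy}) \leq Ce^{-t/2} \qquad \text{for all } t_0 \leq t \leq s \leq r.
\end{equation}
We may therefore define
$$h^{xy} =
\begin{cases}
(A_y^{r+b})^{-1} \circ A_x^{r} & \text{if } r < \infty,\\[2pt]
\displaystyle\lim_{t \to \infty} h_t^{xy} & \text{if } r = \infty.
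\end{cases}$$
The first formula makes sense because both paths end at $\Theta(z,\sigma)$, and it equals $h_r^{xy}$ when $r \geq t_0$. The definition does not depend on $D$. In both cases, \eqref{cauchy eq} gives
\begin{equation} \label{approx eq}
\dist_\infty(h^{xy}, h_t^{xy}) \leq Ce^{-t/2} \qquad (t_0 \leq t \leq r).
\end{equation}

The fiber $\wt E_x$ of the composite bundle is the disjoint union, over $\sigma \in \Sigma$, of the fibers over $\Theta(x,\sigma)$. So the maps $h^{xy}$ together define a map $H_{xy} \colon \wt E_x \to \wt E_y$. We check the hypotheses of Lemma \ref{criterion lem}. Every ingredient is $\Gamma$-equivariant, and $H_{xx} = \id$.

The identity $h^{yy'} \circ h^{xy} = h^{xy'}$ is immediate when $z \in \wt B$. Let $z \in \partial \wt B$, put $b' = b(x,y',z)$, and let $p, p', p''$ be the points $c_{x,\sigma}(t)$, $c_{y,\sigma}(t+b)$ and $c_{y',\sigma}(t+b')$. For large $t$,
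$$h^{yy'}_{t+b} \circ h^{xy}_t = (A_{y'}^{t+b'})^{-1} \circ \tau(p',p'') \circ \tau(p,p') \circ A_x^t.$$
By Lemma \ref{converge lem}, Lemma \ref{ribbon lem}(b) and \eqref{growth eq}, this is within $Ce^{-t/2}$ of $h_t^{xy'}$. All three families converge uniformly to continuous maps of compact spaces, so the identity follows on letting $t \to \infty$.

It remains to prove that $H(e,y) = H_{xy}(e)$ is continuous. Since $\Theta$ is a homeomorphism, $x$ and $\sigma$ are continuous functions of $e$. On the open set where $r < \infty$, the paths $c_{x,\sigma}$ and $c_{y,\sigma}$, reparametrized linearly by $[0,1]$, depend smoothly on $(x,y,\sigma)$. So $H$ is continuous there. Now take a point $(e,y)$ with $r = \infty$, and choose $D > \dist(x,y)$. For each $t \geq t_0$, the conditions $\dist(x,y) < D$ and $r > t$ define an open neighborhood of this point. On this neighborhood, $(e,y) \mapsto h_t^{xy}(e)$ is continuous, by the continuity of $b$ and the first statement of Lemma \ref{converge lem}. By \eqref{approx eq}, it is within $Ce^{-t/2}$ of $H$ there. As $t$ is arbitrary, $H$ is continuous at the given point.

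By Lemma \ref{criterion lem}, the bundle $E \to B$ is flat. \qed

\paragraph{Proof of Theorem \ref{stable thm}.}
Under either hypothesis on $k$, the tangent bundle $TB$ embeds in the trivial bundle of rank $k+1$. For $k \geq 2d-2$ this follows from Whitney's immersion theorem. Let $W$ be a complement, so that $X \cong B \times S^k$. The pullback of $E$ to $X$ is $E \times S^k$, and Theorem \ref{sphere thm} applies. \qed

\paragraph{Proof of the corollaries.}
For Corollary \ref{principal cor}(a), the group $G$ acts transitively on $S^{N-1}$ with connected stabilizer $G_0$. Let $P \to B$ be a principal $G$ bundle, which we may take to be smooth. Since $N - 1 \geq d$, the sphere bundle $P/G_0$ has a section. So $P = P_0 \times_{G_0} G$ for a principal $G_0$ bundle $P_0$. Now
$$P_0 \times G \to B \times (G_0 \backslash G) = B \times S^{N-1}$$
is a principal $G_0 \times G_0$ bundle, and $P$ is its quotient by the diagonal subgroup. Thus $P$ is a smooth bundle over $B \times S^{N-1}$ with connected fiber and connected structure group. As above, $B \times S^{N-1}$ is the sphere bundle of $TB \oplus W$ for some $W$, so Theorem \ref{sphere thm} applies.

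For (b), take $W = 0$. An orientable 3-manifold is parallelizable, so $X \cong B \times S^2$, and $P \times_{\SO(2)} L$ is a principal circle bundle over $X$.

In Corollary \ref{three cor}, if $B$ is hyperbolic then its finite covers are hyperbolic and parallelizable, and Theorem \ref{stable thm} applies with $k = 3$. Suppose that $B$ is not hyperbolic. By the discussion after Theorem \ref{HT thm}, it is enough to find a nonseparating torus in a finite cover. By geometrization, $B$ is Seifert fibered or contains an embedded incompressible torus. In the first case, a finite cover is an oriented circle bundle over an oriented surface of positive genus, and we take the preimage of a nonseparating curve.

In the second case, we may assume that the torus separates. Then $\pi_1(B) = \Gamma_1 *_\Delta \Gamma_2$, where $\Delta \cong \Z^2$ is a proper subgroup of each factor. Abelian subgroups of fundamental groups of Haken 3-manifolds are separable \cite{Hamilton}, so there is a finite quotient of $\pi_1(B)$ in which the image of $\Delta$ is proper in the images of both $\Gamma_i$. In the corresponding cover, every component of the complement of the lifted tori has at least two boundary tori. The dual graph therefore contains a cycle, and a torus on this cycle does not separate. \qed

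\begin{rem} \label{monodromy rem}
Some nontrivial monodromy can be allowed. Let $\Lambda \subset \Diff(M)$ be a finitely generated group whose derivatives grow subexponentially with word length. Examples are groups of isometries, and groups generated by Dehn twists with disjoint supports. Then Theorems \ref{stable thm} and \ref{sphere thm} hold whenever the monodromy of $E$ lies in the image of $\Lambda$ in $\pi_0\Diff(M)$.

Only the proof of Proposition \ref{slow prop} changes. Since $\pi_1(K^{(1)})$ is free, the connection on $E'$ can be chosen flat near $K^{(1)}$, with holonomy in $\Lambda$. For any $\theta > 0$, transport along a path of length $\ell$ in $K^{(1)}$ is then $C_\theta e^{\theta\ell}$-bi-Lipschitz. Removing the exceptional intervals of Lemma \ref{partition lem}(ii) from $[0,T]$ leaves at most $2n+1$ intervals, so transport for time at most $T$ has bi-Lipschitz constant at most $C_\theta^{2n+1}e^{\theta C_1T + 2nC_1C_2}$. This is less than $e^{\epsilon T}$ if $\theta C_1 < \epsilon$ and $T$ is large.
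\end{rem}

\begin{rem}
The argument does not decide which bundles with a prescribed fiber, such as $S^3$, are flat without stabilization, because it needs the fiber to record a point of $\overline B$. It starts from smooth bundles, and produces actions by homeomorphisms only. We do not know whether Theorem \ref{stable thm} holds for all bundles with structure group $\Homeo_0(M)$, whether the holonomy can be made differentiable, or whether $B$ can be replaced by any finite aspherical complex with hyperbolic fundamental group.
\end{rem}


\end{document}
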